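\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\newterm}{\textsf}
\newcommand{\Db}{\operatorname{D}^{\operatorname{b}}}
\newcommand{\MF}{\operatorname{MF}}
\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
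\newcommand{\bT}{\mathbb{T}}
\newcommand{\git}{/\!\!/}
\numberwithin{equation}{section}

\title[Quasi-smooth wall-crossings]{The conjecture of Bondal, Orlov and Kawamata for quasi-smooth wall-crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove embeddings and equivalences of derived categories for smooth varieties related by an elementary or quasi-symmetric wall-crossing in a quasi-smooth stack. In particular, we obtain the conjecture of Bondal, Orlov and Kawamata for a class of flips and flops of moduli spaces of sheaves on arbitrary surfaces. The proof realizes the two sides, locally, as connected components of phases of a Landau--Ginzburg model.
\end{abstract}

\maketitle

\section{Introduction}

Homological Mirror Symmetry predicts that any two mirrors of a Calabi--Yau manifold are derived equivalent. For the mirrors produced by the Batyrev--Borisov construction, this was conjectured by Batyrev and Nill \cite{BN} and proved by Favero and Kelly \cite{FK}. Under mild assumptions these mirrors are also birational \cite{Li}, so the result belongs to a larger prediction.

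\begin{conjecture}[Bondal--Orlov \cite{BO}, Kawamata \cite{Kaw}]\label{conj: DK}
Let $X^+\dashrightarrow X^-$ be a flip or a flop of smooth varieties. Then there is a fully faithful functor $\Db(X^-)\to\Db(X^+)$, which is an equivalence in the case of a flop.
\end{conjecture}

Here $\Db$ is the bounded derived category of coherent sheaves. Our signs record stability conditions, so $X^+$ is the side on which $-K$ is relatively nef.

A flip or flop can be written as a variation of geometric invariant theory quotients: the two sides are semistable loci in a single stack $\fX$. When $\fX$ is smooth, one can compare them using the window subcategories of \cite{HHP, Seg, HL15, BFK, HLS}. However, $\fX$ can be singular even though both sides are smooth. The first class of singular stacks to consider is that of \emph{quasi-smooth} stacks, which are locally derived zero loci of sections of vector bundles. It contains quotients of local complete intersections and moduli stacks of sheaves on surfaces.

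Two approaches to this class are known. Halpern-Leistner \cite{HL20} constructs windows for $\Db$ under a sign condition on the weights of the obstruction spaces, and deduces the conjecture for moduli of sheaves on K3 surfaces. Toda \cite{TodaBook, TodaTheta} replaces the equations of $\fX$ by a superpotential, as Favero and Kelly do, and proves window theorems for the resulting Donaldson--Thomas categories. These categories can be strictly larger than $\Db(X^\pm)$, because the Lagrange multipliers create new semistable points; see Example~\ref{ex: extra}.

In this paper we show that, when $X^+$ and $X^-$ are smooth and birational, their derived categories split off from the larger categories, and the window functors respect the splitting.

\subsection{Results}
We work over $\C$. Let $\fX$ be a quasi-smooth derived stack of finite type with affine diagonal, whose classical truncation has a good moduli space $\pi:\cX\to M$. Let $\ell$ be a line bundle, and let $X^+$ and $X^-$ be the open substacks of $\fX$ which are semistable over $M$ for $\ell$ and $\ell^{-1}$. Write $\bT$ for the tangent complex and $\omega^{-1}:=\det\bT$. The stabilizer $G_x$ of a point $x$ acts on
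\[
N_x:=H^0(\bT_x)\oplus H^1(\bT_x)^\vee .
\]

\begin{definition}\label{def: admissible}
The pair $(\fX,\ell)$ is \newterm{admissible} if every closed point $x$ with $\dim G_x>0$ is of one of the following types.
\begin{enumerate}[(A)]
\item The identity component of $G_x$ is $\gm$, and its weight on $\omega^{-1}_x$ is a nonnegative multiple of its weight on $\ell_x$.
\item The group $G_x$ is connected, $N_x$ is quasi-symmetric, and $\ell_x$ is generic for $N_x$ (see Definition~\ref{def: qs}).
\end{enumerate}
It is \newterm{crepant} if, moreover, $\omega_x$ has weight zero at each point of type (A).
\end{definition}

\begin{theorem}[=Theorem~\ref{thm: main}]\label{thm: intro}
Let $(\fX,\ell)$ be admissible. Assume that $X^+$ and $X^-$ are smooth Deligne--Mumford stacks and that $X^+\cap X^-$ is dense in both. Then there is a $\op{Perf}(M)$-linear fully faithful functor
\[
\Db(X^-)\longrightarrow\Db(X^+)
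\]
which is the identity on $X^+\cap X^-$. If $(\fX,\ell)$ is crepant, it is an equivalence.
\end{theorem}

We impose no sign condition on the obstruction spaces, and $\fX$ need not be a global zero locus. The theorem applies to flips and flops of smooth varieties whose $\Z$-graded section algebra is a local complete intersection (Corollary~\ref{cor: lci}). It also applies to birational wall-crossings of unobstructed moduli spaces of sheaves on any smooth projective surface: flips in rank two, and flops in every positive rank (Corollary~\ref{cor: surfaces}).

This falls short of Conjecture~\ref{conj: DK}. The stack attached to a general flop is not quasi-smooth, and we do not treat stabilizers beyond types (A) and (B).

The local windows we use are those of \cite{Seg, HLS}. The idea of gluing them by measuring weights on Koszul complexes is due to Toda \cite{TodaBook}; we give a direct proof of the version we need. What we add is the passage from phases of the Landau--Ginzburg model back to $X^\pm$, in Lemma~\ref{lem: split} and Proposition~\ref{prop: local}.

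\subsection{Plan of the Paper}
Section~\ref{sec: prelim} describes $\fX$ locally. Section~\ref{sec: MF} recalls categories of factorizations and the theorem of Isik and Shipman. In Section~\ref{sec: linear} we compare the two phases of a local model, and in Section~\ref{sec: intrinsic} we describe the comparison without reference to the model. The theorem is proved in Section~\ref{sec: proof} and applied in Section~\ref{sec: apps}.

\section{Preliminaries}\label{sec: prelim}

\subsection{Quasi-Smooth Stacks and Semistable Loci}
A derived stack is \newterm{quasi-smooth} if its tangent complex is perfect of amplitude $[-1,1]$. We have $H^{-1}(\bT_x)=\op{Lie}G_x$, and $\fX$ is smooth at $x$ exactly when $H^1(\bT_x)=0$. This is the meaning of smoothness in Theorem~\ref{thm: intro}. For an \'etale map $U\to M$, a subscript $U$ denotes base change. All categories carry their dg enhancements, so that $U\mapsto\Db(\fX_U)$ is an \'etale sheaf of categories.

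A point is \newterm{semistable} for $\ell$ if, \'etale locally on $M$, some section of a positive power of $\ell$ does not vanish there. We use the same definition on any stack which is affine over $\cX$.

\begin{lemma}\label{lem: common}
There is an open subspace $M^\circ\subseteq M$ with $X^+\cap X^-=\pi^{-1}(M^\circ)$.
\end{lemma}
\begin{proof}
Let $z\in X^+\cap X^-$. Choose local sections $a$ of $\ell^n$ and $b$ of $\ell^{-n}$ which do not vanish at $z$. Then $ab$ is a local function on $M$ which is nonzero at $\pi(z)$, and every point where it is nonzero lies in $X^+\cap X^-$.
\end{proof}

\begin{definition}\label{def: qs}
Let $N$ be a representation of a connected reductive group. It is \newterm{quasi-symmetric} if the weights of $N$ on each line through the origin sum to zero. A character is \newterm{generic} for $N$ if it lies in no proper subspace spanned by weights of $N$ and roots.
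\end{definition}

\subsection{Charts}
Let $x$ be a closed point. Its stabilizer $G$ is reductive. We use the following local structure theorem \cite{AHR}, in its derived form \cite[\S4.2]{HL20}, \cite[\S3.1]{TodaBook}.

\begin{theorem}\label{thm: chart}
There are a smooth connected affine $G$-variety $Y$ with a fixed point $y_0$, a representation $E$ of $G$, and an equivariant map $s:Y\to E$ with $s(y_0)=0$ and $ds(y_0)=0$, with the following property. If $Z$ is the derived zero locus of $s$ and $U:=Z^{\op{cl}}\git G$, then there are an \'etale map $U\to M$ and an isomorphism $[Z/G]\cong\fX_U$ under which $y_0$ lies over $x$.
\end{theorem}

Set $T:=T_{y_0}Y$, so that $T=H^0(\bT_x)$ and $E=H^1(\bT_x)$. By \newterm{shrinking} we mean inverting an invariant function on $Y$ which is nonzero at $y_0$. After shrinking we may assume that $\ell$ is induced by the character $\chi:=\ell_x$. By Luna's fundamental lemma \cite{Luna}, we may also assume that
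\begin{equation}\label{eq: Luna}
Y\cong T\times_{T\git G}Y\git G,\qquad\text{with } Y\git G\to T\git G \text{ \'etale}.
\end{equation}
Finally, we replace $(Y,E,s)$ by $(Y\times\mathbb A^1,E\oplus\C,s\oplus\op{id})$. This leaves $Z$ unchanged, adds a trivial summand to $T$ and to $E$, and ensures that $s\neq0$. We call the result a \newterm{chart} at $x$.

Given a chart, set
\[
N:=T\oplus E^\vee,\qquad V:=Y\times E^\vee,\qquad w(y,p):=\langle p,s(y)\rangle .
\]
Up to trivial summands, $N$ is $N_x$. Let $N^\pm$, $V^\pm$ and $Y^\pm$ be the semistable loci for $\chi^{\pm1}$. By \eqref{eq: Luna}, $V^\pm$ is the preimage of $N^\pm$. Semistability is compatible with closed embeddings, so
\begin{equation}\label{eq: ss}
X^\pm_U=[(Z\cap Y^\pm)/G],\qquad V^\pm\cap(Y\times0)=Y^\pm .
\end{equation}
We also have $Y^\pm\times E^\vee\subseteq V^\pm$. This inclusion can be strict.

\section{Categories of Factorizations}\label{sec: MF}

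Let an auxiliary $\gm$, the \newterm{$R$-charge}, dilate $E^\vee$. The function $w$ is $G$-invariant and has weight one. A \newterm{factorization} on an invariant open set $V'\subseteq V$ is a sequence of $G\times\gm$-equivariant vector bundles
\[
\cdots\to P^{i}\xrightarrow{d}P^{i+1}\to\cdots,\qquad P^{i+2}=P^i(1),\qquad d^2=w,
\]
in which $d$ is periodic as well. Let $\MF(V')$ be the idempotent completion of the derived category of factorizations. We use the following standard facts \cite{Orl04, Orl11, PV}.

\begin{enumerate}[(F1)]
\item Morphisms from $P$ to $Q$ are computed by the invariant derived sections of the complex $\mathcal Hom(P,Q)$.
\item Taking cokernels identifies $\MF(V')$ with the idempotent completion of the equivariant category of singularities $\Db/\op{Perf}$ of $V'\cap w^{-1}(0)$.
\item Every object is supported on the critical locus of $w$. If this locus is a disjoint union of invariant closed sets $C_1$ and $C_2$, then restriction gives
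\[
\MF(V')\cong\MF(V_1')\oplus\MF(V_2')
\]
for any invariant open sets $V_i'\subseteq V'$ which meet the critical locus in $C_i$.
\end{enumerate}

The critical locus of $w$ is $\{s(y)=0,\ p\circ ds(y)=0\}$. Its quotient by $G$ is the base change to $U$ of the stack
\[
\Omega:=\op{Spec}_{\cX}\op{Sym}\mathcal H^1(\bT),
\]
which is defined without charts. Every $F\in\Db(\fX)$ has a closed \newterm{singular support} $\op{SS}(F)\subseteq\Omega$, whose formation is \'etale local \cite{AG}.

\begin{theorem}[Isik, Shipman]\label{thm: IS}
There is a $\op{Perf}([Y/G])$-linear equivalence
\[
\Db([Z/G])\cong\MF(V),\qquad F\mapsto\widehat F,
\]
compatible with restriction to invariant open subsets of $Y$, such that:
\begin{enumerate}[a)]
\item the part of $\widehat F|_{Y\times0}$ of $R$-charge zero is the pushforward of $F$ to $Y$;
\item the support of $\widehat F$ is $\op{SS}(F)$.
\end{enumerate}
\end{theorem}
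\begin{proof}
The functor is pullback to $Z\times E^\vee$ followed by pushforward to $V$, so a) is base change. The equivalence is proved in \cite{Isik, Shipman}. For derived zero loci with a group action, and for b), see \cite[\S2.3]{TodaBook} and \cite[Appendix H]{AG}.
\end{proof}

From now on we assume the hypotheses of Theorem~\ref{thm: intro}. Set
\[
\cE^\pm:=\MF\bigl(V^\pm\setminus(Z\times0)\bigr).
\]

\begin{lemma}\label{lem: split}
Restriction gives an equivalence
\[
\MF(V^\pm)\cong\Db(X^\pm_U)\oplus\cE^\pm .
\]
The objects of $\cE^\pm$ are supported over the complement of $M^\circ$.
\end{lemma}
\begin{proof}
Let $C$ be the critical locus of $w$ on $V^\pm$, and let $C_1$ be the closed subset where $p=0$. Since $X^\pm$ is smooth, $ds$ is surjective along $Z\cap Y^\pm$. Hence a critical point with $y\in Y^\pm$ has $p=0$. Together with \eqref{eq: ss}, this gives
\[
C_1=C\cap(Y^\pm\times E^\vee),
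\]
so $C_1$ is also open in $C$. Now apply (F3), and apply Theorem~\ref{thm: IS} over $Y^\pm$. At a point of $C\setminus C_1$ we have $y\notin Y^\pm$, which proves the last claim by Lemma~\ref{lem: common}.
\end{proof}

\begin{example}\label{ex: extra}
Let $\gm$ act with weight $1$ on $x_1,\ldots,x_m$, weight $-1$ on $y_1,\ldots,y_l$, and weight $e+1$ on $z_1,\ldots,z_l$. Take
\[
s=f(x)+\textstyle\sum_i y_iz_i,
\]
where $f$ is a nonsingular form of degree $e\geq2$, and let $\chi$ have weight one. Both $X^+=\{(x,z)\neq0\}$ and $X^-=\{y\neq0\}$ are smooth. The multiplier $p$ has weight $-e$, so $V^-$ contains the critical points with $p\neq0$ and $x=y=z=0$. By Kn\"orrer periodicity, $\cE^-$ is the category of graded factorizations of $f$.
\end{example}

\section{Group Actions on Affine Space}\label{sec: linear}

Fix a chart. For a cocharacter $\lambda$ and a representation $A$, let $|A|_\lambda$ be the sum of the positive $\lambda$-weights of $A$. Fix once and for all an irrational number $\epsilon$, and set
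\begin{equation}\label{eq: eta}
\eta(\lambda):=\min_{\pm}\bigl(|N|_{\pm\lambda}-|\op{Lie}G|_{\pm\lambda}\bigr),\qquad
\delta:=\tfrac12\det E^\vee+\epsilon\chi .
\end{equation}

\begin{definition}
A representation of $G$ is \newterm{allowed} if, for every cocharacter $\lambda$, its $\lambda$-weights $m$ satisfy
\[
|m-\langle\lambda,\delta\rangle|\leq\eta(\lambda)/2 .
\]
Let $\cT$ be the vector bundle induced by the sum of the allowed irreducible representations.
\end{definition}

\begin{proposition}[Segal, Halpern-Leistner--Sam]\label{prop: tilting}
For both signs, restriction gives an isomorphism
\[
\op{End}_{[V/G]}(\cT)\cong\op{RHom}_{[V^\pm/G]}(\cT,\cT).
\]
The bundle $\cT$ generates $\Db([V^-/G])$. In the crepant case it also generates $\Db([V^+/G])$.
\end{proposition}
\begin{proof}
By \eqref{eq: Luna}, $V$ is obtained from $N$ by an affine flat base change. So it is enough to prove the statement for $N$. If $G$ is finite, then $N^\pm=N$ and all representations are allowed.

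Suppose that $x$ has type (A). The character $\chi$ is nontrivial on the identity component, for otherwise $x$ would be a point of $X^+$ with infinite stabilizer. Hence the identity component is central. Identify it with $\gm$ so that $\chi$ has positive weight. Then $N^+$ and $N^-$ are the loci where the components in $N_{>0}$ and $N_{<0}$, respectively, are nonzero. Let $\eta_+$ and $-\eta_-$ be the sums of the positive and of the negative weights of $N$. The weight of $\omega_x^{-1}$ is $\eta_+-\eta_-$. Thus $\eta_+\geq\eta_-$, with equality in the crepant case. As $\epsilon$ is irrational, the allowed weights are $\eta_-$ consecutive integers.

If $\eta_-=0$, then $\cT=0$ and $N^-$ is empty. Otherwise, the local cohomology of $\cO_N$ along $N\setminus N^\pm$ has weights of absolute value at least $\eta_\pm$. Two allowed weights differ by less than this, which gives the isomorphism. The Koszul complex of $N_{<0}$ is exact on $N^-$. Its extreme terms are line bundles whose weights differ by $\eta_-$, and the other terms have weights strictly in between. By induction on the distance of the weight from the allowed range, $\cT$ generates every bundle induced from a representation, and hence generates $\Db([N^-/G])$. The same argument applies to $N^+$ when $\eta_+=\eta_-$.

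Suppose that $x$ has type (B). If the weights of $N$ do not span the character space, then their span does not contain $\chi$. Averaging over the Weyl group gives a central cocharacter which fixes $N$ and pairs nontrivially with $\chi$. In this case $N^\pm$ are empty and $\cT=0$.

If the weights span, then the allowed weights are the lattice points of $\delta+\nabla$, where
\[
\nabla:=\{\mu \mid |\langle\lambda,\mu\rangle|\leq\eta(\lambda)/2\text{ for all }\lambda\}.
\]
Theorem 3.2 of \cite{HLS} states that, for a quasi-symmetric representation and a generic character, the subcategory of $\Db([N/G])$ generated by the representations with weights in $\delta+\nabla$ restricts equivalently to the semistable locus, provided that no lattice point lies on the boundary of $\delta+\nabla$. We check this proviso. By quasi-symmetry the two terms in the minimum \eqref{eq: eta} agree, so $\eta$ is linear on the cones of the fan cut out by the weights and roots. Hence $\nabla$ is defined by the inequalities for the rays $\lambda$ of this fan. Genericity gives $\langle\lambda,\chi\rangle\neq0$ for each ray, so $\langle\lambda,\delta\rangle$ is irrational. Therefore no lattice point gives an equality.
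\end{proof}

Let $\cP\subseteq\MF(V)$ be the thick subcategory generated by the factorizations whose terms are summands of sums of $R$-charge twists of $\cT$.

\begin{proposition}\label{prop: phases}
The restriction $\cP\to\MF(V^-)$ is an equivalence. The restriction $\cP\to\MF(V^+)$ is fully faithful, and is an equivalence in the crepant case.
\end{proposition}
\begin{proof}
Full faithfulness follows from (F1) and Proposition~\ref{prop: tilting}, applied to each term of $\mathcal Hom(P,Q)$. The category $\cP$ is idempotent complete, so it remains to show that it generates $\MF(V^\pm)$ whenever $\cT$ generates $\Db([V^\pm/G])$.

Let $\Lambda:=\op{End}_{[V/G]}(\cT)$, a noetherian ring graded by $R$-charge in which $w$ is a central nonzerodivisor. The bundle $\cT$ is tilting on $[V^\pm/G]$. Its restriction to the hypersurface $w=0$ is therefore tilting, with endomorphism ring $\Lambda/w$. An equivariant coherent sheaf on this hypersurface corresponds to a bounded complex of finite graded $\Lambda/w$-modules. The complex is perfect over $\Lambda$, since $V^\pm$ is smooth. Modulo perfect complexes over $\Lambda/w$, it is a shift of a high syzygy module, which has projective dimension at most one over $\Lambda$. Such a module is the cokernel of a factorization of $w$ by graded projective $\Lambda$-modules, and this factorization defines an object of $\cP$. We conclude by (F2).
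\end{proof}

Combining this with Lemma~\ref{lem: split}, we obtain a fully faithful functor
\begin{equation}\label{eq: j}
j:\Db(X^-_U)\oplus\cE^-\longrightarrow\Db(X^+_U)\oplus\cE^+ .
\end{equation}
It is linear over $\cO(Y)^G$. The next statement is where birationality enters.

\begin{proposition}\label{prop: local}
The functor $j$ takes $\Db(X^-_U)$ into $\Db(X^+_U)$. In the crepant case it restricts to an equivalence between them.
\end{proposition}
\begin{proof}
Let $B$ be a vector bundle on $X^-_U$, and write $j(B)=B_1'\oplus B_2'$ with $B_1'\in\Db(X^+_U)$ and $B_2'\in\cE^+$. Since $j$ is fully faithful, this comes from a decomposition $B=B_1\oplus B_2$, and
\[
\op{End}(B_2)\cong\op{End}(B_2')
\]
as $\cO(Y)^G$-modules. Let $f\in\cO(Y)^G$ vanish on the part of $U$ lying outside $M^\circ$. By Lemma~\ref{lem: split}, $B_2'$ becomes zero after inverting $f$, so a power of $f$ kills its identity. The same power kills the identity of $B_2$. It follows that $B_2$ vanishes on the dense open substack $X^+_U\cap X^-_U$. But $B_2$ is a summand of a vector bundle, so $B_2=0$.

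Vector bundles generate the derived category of the smooth quotient stack $X^-_U$, which proves the first claim. In the crepant case $j$ is an equivalence, and the same argument applies to $j^{-1}$.
\end{proof}

\section{Intrinsic Interpretation}\label{sec: intrinsic}

To glue the functors of Proposition~\ref{prop: local}, we describe $\cP$ in terms of $\fX$ alone.

\subsection{Weights of a Coherent Complex}
Let $z$ be any $\C$-point of $\fX$, and let $\lambda$ be a cocharacter of $G_z$. A \newterm{presentation} of $(z,\lambda)$ is an affine derived scheme $S$ with a $\gm$-action and a fixed point $y$, together with a smooth map $[S/\gm]\to\fX$ inducing $(z,\lambda)$ at $y$. Presentations exist: take $S=Z$ in a chart containing $z$.

Let $\mathfrak m$ be the maximal ideal of the classical local ring of $S$ at $y$, and let $t$ be a list of homogeneous functions generating $\mathfrak m$. For $F\in\Db(\fX)$, let $K(t;F)$ be the summand supported at $y$ of the Koszul complex of $t$ on $F|_S$. Its cohomology is a finite-dimensional representation of $\gm$. We write $\op{hull}$ for the convex hull of the set of weights.

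\begin{lemma}\label{lem: weights}
There is an interval $I(F;z,\lambda)$, possibly empty, such that for every presentation and every $t$,
\[
\op{hull}K(t;F)=I(F;z,\lambda)+\op{hull}\bigl(\textstyle\bigwedge^\bullet R_t\bigr).
\]
Here $R_t$ is the kernel of the map from the graded vector space with basis $t$ to $\mathfrak m/\mathfrak m^2$.
\end{lemma}
\begin{proof}
Choose a sublist $t'$ which gives a basis of $\mathfrak m/\mathfrak m^2$. The other members of $t$ vanish in $H^0(K(t';\cO))=\C$, so
\[
K(t;F)\cong K(t';F)\otimes\textstyle\bigwedge^\bullet R_t .
\]
It remains to show that $\op{hull}K(t';F)$ is independent of all choices. For a fixed presentation, apply the displayed formula to the concatenation of two minimal lists. The two lists have the same weights, and intervals cancel in Minkowski sums.

Given two presentations $S_1$ and $S_2$, the maps $[S_i/\gm]\to\fX\times B\gm$ are smooth and affine. Their fiber product is a third presentation, smooth over both. So it suffices to treat a smooth equivariant map $S_2\to S_1$. A minimal list on $S_2$ consists of a minimal list on $S_1$ and relative coordinates. The relative coordinates form a regular sequence whose zero locus is \'etale over $S_1$ at the marked point. Hence the two Koszul complexes agree.
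\end{proof}

\subsection{The Window}
In analogy with \eqref{eq: eta}, set
\begin{align*}
\eta(z,\lambda)&:=\min_\pm\bigl(|N_z|_{\pm\lambda}-|\op{Lie}G_z|_{\pm\lambda}\bigr),\\
\delta(z,\lambda)&:=\bigl\langle\lambda,\ \tfrac12\det H^1(\bT_z)^\vee+\epsilon\,\ell_z\bigr\rangle .
\end{align*}

\begin{definition}
For $U$ \'etale over $M$, let $\cW(U)\subseteq\Db(\fX_U)$ consist of the $F$ such that, for all $(z,\lambda)$ and all $m\in I(F;z,\lambda)$,
\[
|m-\delta(z,\lambda)|\leq\eta(z,\lambda)/2 .
\]
\end{definition}

This is a thick subcategory, and membership in it is \'etale local on $U$.

\begin{proposition}\label{prop: intrinsic}
Fix a chart, and let $F\in\Db(\fX_U)$.
\begin{enumerate}[a)]
\item If $\widehat F\in\cP$, then $F\in\cW(U)$.
\item If $F\in\cW(U)$, then $\widehat F\in\cP$ after shrinking the chart.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $y\in Z$ be fixed by a cocharacter $\lambda$ of $G$. By \eqref{eq: Luna}, the tangent complex at $y$ is $\op{Lie}G\to T\to E$ as a complex of $\lambda$-representations. Let $A$ be the image of the second map. Then
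\[
\eta(\lambda)=\eta(y,\lambda)+|A|_\lambda+|A|_{-\lambda},\qquad
\langle\lambda,\delta\rangle=\delta(y,\lambda)+\tfrac12\langle\lambda,\det A^\vee\rangle .
\]
Take for $t$ a system of homogeneous local coordinates on $Y$ at $y$. Then $R_t\cong A^\vee$, and by Theorem~\ref{thm: IS} a), $K(t;F)$ is the part of $R$-charge zero of the fiber of $\widehat F$ at $(y,0)$. The interval $\op{hull}(\bigwedge^\bullet A^\vee)$ has length $|A|_\lambda+|A|_{-\lambda}$ and midpoint $\frac12\langle\lambda,\det A^\vee\rangle$. So, by Lemma~\ref{lem: weights}, the condition defining $\cW$ at $(y,\lambda)$ is equivalent to
\begin{equation}\label{eq: fiber}
|m-\langle\lambda,\delta\rangle|\leq\eta(\lambda)/2\quad\text{for all $\lambda$-weights $m$ of }H^*\bigl(\widehat F|_{(y,0)}\bigr).
\end{equation}
This holds for the generators of $\cP$, which proves a).

For b), represent $\widehat F$ by a factorization $P$ on the affine variety $V$. After shrinking, the graded form of Nakayama's lemma shows that each $P^i$ is induced from its fiber at $(y_0,0)$. This fiber is a complex of $G\times\gm$-representations. Split it periodically as $H^i\oplus B^i\oplus C^i$, where $H^i$ is the cohomology and $d:C^i\to B^{i+1}$ is an isomorphism. The determinant of the corresponding block of $d$ on $V$ is a $G\times\gm$-invariant function, hence an element of $\cO(Y)^G$, and it is nonzero at $y_0$. Shrink so that the determinants for $i=0,1$ are invertible. Gaussian elimination then gives a homotopy equivalence between $P$ and a factorization with terms $H^i\otimes\cO_V$. By \eqref{eq: fiber} at $y_0$, each $H^i$ is allowed.
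\end{proof}

\section{Proof of the Main Theorem}\label{sec: proof}

The category $\cW$ still contains the unwanted summands $\cE^-$. We remove them with a condition on singular support. Let $\Omega^-\subseteq\Omega$ be the semistable locus for the pullback of $\ell^{-1}$, and set
\[
\cW^\circ(U):=\{F\in\cW(U)\mid \op{SS}(F)\cap\Omega^-_U\text{ lies in the zero section}\}.
\]
Both conditions are local, so $\cW^\circ$ is an \'etale sheaf of categories on $M$. It is stable under tensoring with perfect complexes pulled back from the base.

\begin{theorem}\label{thm: main}
Under the hypotheses of Theorem~\ref{thm: intro}, the restriction
\[
r_-:\cW^\circ(M)\to\Db(X^-)
\]
is an equivalence, and $r_+:\cW^\circ(M)\to\Db(X^+)$ is fully faithful. In the crepant case $r_+$ is an equivalence. The functor $r_+r_-^{-1}$ is $\op{Perf}(M)$-linear and is the identity on $X^+\cap X^-$.
\end{theorem}

\begin{proof}
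In a chart, $\Omega^-_U$ is the quotient by $G$ of the critical locus of $w$ on $V^-$. By Theorem~\ref{thm: IS} b), the condition on singular support says that $\widehat F|_{V^-}$ has zero component in $\cE^-$.

We first prove that $r_\pm$ are fully faithful on $\cW^\circ(U)$ for every \'etale $U\to M$. Let $F,F'\in\cW^\circ(U)$. The map
\[
\op{RHom}(F,F')\to\op{RHom}(r_\pm F,r_\pm F')
\]
is induced by a map of quasi-coherent complexes on $U$. It is therefore enough to show that it is an isomorphism in some chart at each closed point of $\fX_U$. By Proposition~\ref{prop: intrinsic} b), we may choose the chart so that $\widehat F,\widehat F'\in\cP$. Proposition~\ref{prop: phases} then gives
\[
\op{RHom}(F,F')\cong\op{RHom}_{\MF(V^\pm)}\bigl(\widehat F|_{V^\pm},\widehat F'|_{V^\pm}\bigr).
\]
The restrictions to $V^-$ lie in the summand $\Db(X^-_U)$ by assumption. Hence the restrictions to $V^+$ lie in the summand $\Db(X^+_U)$ by Proposition~\ref{prop: local}. By Lemma~\ref{lem: split}, the right-hand side is $\op{RHom}(r_\pm F,r_\pm F')$.

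Next, fix a chart and let $B\in\Db(X^-_U)$. By Proposition~\ref{prop: phases} there is an $F$ with $\widehat F\in\cP$ and
\[
\widehat F|_{V^-}\cong B\oplus0\in\Db(X^-_U)\oplus\cE^- .
\]
By Proposition~\ref{prop: intrinsic} a), $F$ lies in $\cW^\circ(U)$, and $r_-F\cong B$. So $r_-$ is locally essentially surjective. Moreover $r_+F\cong j(B)$, so in the crepant case $r_+$ is locally essentially surjective by Proposition~\ref{prop: local}.

A morphism of sheaves of categories which is fully faithful and locally essentially surjective is an equivalence. The last assertion holds because $r_+$ and $r_-$ are both given by restriction.
\end{proof}

\begin{remark}
The density of $X^+\cap X^-$ cannot be omitted. Let $\gm$ act on $\mathbb A^n$ with weight $-1$, let $s$ be a nonsingular form of degree $n\geq3$, and let $\chi$ have weight one. Then $X^-$ is a Calabi--Yau hypersurface and $X^+$ is empty. The functor \eqref{eq: j} identifies $\Db(X^-)$ with $\cE^+$, which is the Landau--Ginzburg/Calabi--Yau correspondence \cite{HHP, Seg, Shipman}. The equivalence of \cite{FK} likewise exchanges different components of a critical locus. Proposition~\ref{prop: local} says that this cannot happen when the two components share a dense open set.
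\end{remark}

\section{Applications}\label{sec: apps}

\subsection{Flips and Flops}
Let $f_\pm:X^\pm\to M$ be small projective birational morphisms from smooth varieties to a normal variety. Let $L$ be an $f_+$-ample line bundle whose strict transform is $f_-$-antiample. Assume that $-K_{X^+}$ is $\Q$-linearly equivalent over $M$ to $cL$, with $c\geq0$.

\begin{corollary}\label{cor: lci}
If $Z:=\op{Spec}_M\bigoplus_{n\in\Z}f_{+*}L^n$ is a local complete intersection, then there is a fully faithful functor $\Db(X^-)\to\Db(X^+)$. It is an equivalence if $c=0$.
\end{corollary}
\begin{proof}
The stack $\fX=[Z/\gm]$ is quasi-smooth with good moduli space $M$. The semistable loci for the tautological line bundle $\ell$ and its inverse are $X^+$ and $X^-$. The variety $Z$ is normal, and the unstable loci have codimension at least two. So the relation between $K_{X^+}$ and $L$ extends to $\fX$, and every fixed point has type (A). Now apply Theorem~\ref{thm: intro}.
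\end{proof}

\subsection{Moduli of Sheaves on Surfaces}
Let $S$ be any smooth projective surface and $H$ an ample divisor. For $B\in\op{NS}(S)_\Q$, the \newterm{$B$-twisted stability} of torsion-free sheaves is defined by the polynomial
\[
m\mapsto\chi(\mathcal F(mH-B))/\op{rk}\mathcal F .
\]
Changes of polarization factor into changes of the twist \cite{MW}. Fix a rank $r>0$, a determinant, and a second Chern class, and let $M_B$ be the moduli space of $B$-twisted semistable sheaves with these invariants.

Fix a twist $B_0$. Let $\mathcal F$ be $B_0$-twisted semistable, and let $0\neq\mathcal F'\subsetneq\mathcal F$ have the same polynomial. Set
\[
\xi(\mathcal F'):=r\,c_1(\mathcal F')-\op{rk}(\mathcal F')\,c_1(\mathcal F).
\]
These classes form a finite set $\Xi\subseteq\op{NS}(S)_\Q$. Let $B$ satisfy $B\cdot\xi\neq0$ for all $\xi\in\Xi$; a general $B$ does so if the numerical class of $\mathcal F$ is primitive. Set $M^\pm:=M_{B_0\pm tB}$ for small $t>0$. These spaces parametrize stable sheaves.

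\begin{corollary}\label{cor: surfaces}
Assume that the traceless obstruction space $\op{Ext}^2(\mathcal F,\mathcal F)_0$ vanishes for all $\mathcal F$ in $M^+$ and in $M^-$, and that the sheaves common to both are dense in each.
\begin{enumerate}[a)]
\item If $r=2$ and $(K_S\cdot\xi)(B\cdot\xi)\geq0$ for all $\xi\in\Xi$, then there is a fully faithful functor $\Db(M^-)\to\Db(M^+)$.
\item If $r$ is arbitrary and $K_S\cdot\xi=0$ for all $\xi\in\Xi$, then $\Db(M^-)\cong\Db(M^+)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $\fX$ be the derived stack of $B_0$-twisted semistable sheaves with fixed determinant, rigidified by the scalars \cite{STV, TodaBook}. It is quasi-smooth with good moduli space $M_{B_0}$, and
\[
N_{\mathcal F}=\op{Ext}^1(\mathcal F,\mathcal F)_0\oplus\op{Ext}^2(\mathcal F,\mathcal F)_0^\vee .
\]
Its closed points are the polystable sheaves $\mathcal F=\bigoplus_iW_i\otimes\mathcal F_i$, with stabilizer $(\prod_i\op{GL}(W_i))/\gm$. Take for $\ell$ a determinant line bundle on which the cocharacter scaling a summand $\mathcal F'$ acts with weight a fixed positive multiple of $B\cdot\xi(\mathcal F')$. By the Hilbert--Mumford criterion, $X^\pm=M^\pm$. These are smooth by assumption.

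For $i\neq j$, the representation $\op{Hom}(W_i,W_j)$ occurs in $N_{\mathcal F}$ with multiplicity
\[
a_{ij}=\dim\op{Ext}^1(\mathcal F_i,\mathcal F_j)+\dim\op{Ext}^2(\mathcal F_j,\mathcal F_i).
\]
Write $r_i=\op{rk}\mathcal F_i$ and $\xi_i=\xi(\mathcal F_i)$. Since $\op{Hom}(\mathcal F_i,\mathcal F_j)=0$, Riemann--Roch gives
\[
a_{ij}-a_{ji}=\chi(\mathcal F_j,\mathcal F_i)-\chi(\mathcal F_i,\mathcal F_j)=\tfrac1r\,K_S\cdot(r_i\xi_j-r_j\xi_i).
\]

In case a), a closed point with nontrivial stabilizer is a sum $\mathcal F_1\oplus\mathcal F_2$ of non-isomorphic sheaves of rank one, and its stabilizer is $\gm$. Scaling $\mathcal F_1$ acts on $\omega^{-1}$ with weight $a_{21}-a_{12}=K_S\cdot\xi_1$. So the point has type (A).

In case b), we have $a_{ij}=a_{ji}$. Thus $N_{\mathcal F}$ is self-dual, hence quasi-symmetric. Its weights and the roots are differences $e_a-e_b$ of standard characters. A proper subspace spanned by such differences is annihilated by the cocharacter scaling some proper nonzero summand $\mathcal F'$. Since $B\cdot\xi(\mathcal F')\neq0$, the character $\ell_{\mathcal F}$ is generic. So the point has type (B).

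Both claims now follow from Theorem~\ref{thm: intro}.
\end{proof}

\end{document}
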